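\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\df}[1]{\emph{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\out}{\mathrm{out}}
\newcommand{\State}{\textit{State}}
\newcommand{\Next}{\textit{Next}}
\newcommand{\Symb}{\textit{Symbol}}
\newcommand{\Flag}{\textit{Flag}}

\begin{document}

\title{A Turing Machine Resisting a Constant Rate of Adversarial Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
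We study Turing machines whose steps can be overridden by an adversary, who then
chooses the new state, the symbols written and the moves of the heads.
We construct one multitape machine that performs any computation, with polynomial
slowdown, while a constant fraction of its steps is overridden.
The only restriction on the faults is on their clustering: for an absolute constant
$\eps>0$ and any fixed $\delta>0$, each time interval $I\subseteq[0,t)$ may contain
$\eps|I|+O(t^{1-\delta})$ of them.
Earlier machines needed the faults to be isolated or random.
The input is given in a repetition code that does not depend on the running time,
and no hierarchy of simulations is used.
No one-tape machine has this property.
\end{abstract}

\section{Introduction}

\subsection{The problem}

Suppose that noise can override the transition function of a Turing machine, so
that neither the finite control, nor the writing, nor the motion of the heads can
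be trusted.
\c{C}apuni and G\'acs~\cite{CG12} asked under which kinds of noise arbitrary
computations remain possible.
For each $\beta$ they gave a one-tape machine that survives bursts of $\beta$ faults
separated by fault-free stretches of length $O(\beta^2)$.
Later~\cite{CG21} they used a hierarchy of such machines, each simulating the next,
to withstand \emph{random} faults of small constant probability, with slowdown
$(\log t)^{O(\log\log\log t)}$.
That proof uses the fact that random faults split into well-separated bursts, the
longer ones being very rare.
An adversary need not behave in this way.

We show that computation is possible against an all-knowing adversary who controls
a constant fraction of the steps.
One machine works for all burst lengths, and the bursts may grow almost as fast as
the elapsed time.
The machine may never get more than a constant number of consecutive correct steps.
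We know of no earlier Turing machine that tolerates worst-case noise of this kind.
Ours has several tapes, and we show that this cannot be avoided.

For parallel models the subject is much older.
Random faults were overcome in circuits by von Neumann~\cite{vN}, and in cellular
automata by G\'acs and Reif~\cite{GR}, using a rule of Toom~\cite{Toom}, and by
G\'acs~\cite{G86,G01}.
Adversarial faults in circuits were studied in~\cite{GS,Sp}.
Recently Anshu, Breuckmann, Golowich, Nguyen and Vazirani~\cite{ABGNV} showed how to
tolerate an $N^{-o(1)}$ fraction of them in each layer of a circuit of width $N$.
For two communicating parties, Schulman~\cite{Sch} tolerated a constant fraction of
adversarial errors on the channel.
All these models supply some reliable structure for free: the wiring, the parallel
updating of all cells, or the parties' own computers.
A noisy Turing machine has none of these.

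\subsection{Repeating every step}

The obvious plan is to repeat every symbol and every step about $\La$ times, where
$\La$ is larger than any burst, and to take majorities as in~\cite{vN}.
It meets two obstacles.

First, the machine must know which step it is repeating, and when to stop.
The finite control cannot remember this.
Marks on the tapes can be forged, and forged marks can trap the heads in a short
cycle.
Our machine passes a batch of tokens around a ring of twelve counters, and the
location of the batch tells it what to do.
Every attempt to mislead the ring uses up the forged material, so the time lost is
proportional to the number of faults.

Second, the number $\La$ can only be held in unary, and each time it is copied the
adversary can multiply it by $1\pm\Theta(\eps)$.
If it shrinks, the computation is lost.
If we guard against this by making it grow, the slowdown is exponential.
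We therefore keep $\La$ as the distance between two boundaries on a \df{ruler} tape,
which is repaired in place and never copied.
A repair blurs the boundaries by an amount that depends on the burst length, but
\emph{not} on $\La$.
So the ruler lasts for polynomially many uses.
Before it wears out it is replaced by a longer one, and this happens only
logarithmically many times.

Several ingredients have relatives elsewhere.
The ring recalls self-stabilizing token rings~\cite{Dij} and the clocks and
oscillators of population protocols~\cite{AAE,DK}.
The ruler is repaired with Page's cumulative sum test~\cite{Page}, which erodes
islands from one side as in~\cite{GKL}.
The terms ``colony'' and ``work period'' come from~\cite{CG12,G86}.
We use no result of these papers.

\subsection{Turing machines}

\begin{definition}[Machine, history]
A $k$-tape Turing machine has a finite set $\Gamma$ of states, a finite alphabet
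$\Sigma$ containing a blank, a transition function
$\Gamma\times\Sigma^k\to\Gamma\times\Sigma^k\times\{-1,0,1\}^k$, and an output function
$\out:\Gamma\to\{0,1,*\}$.
The output $*$ means ``no answer yet''.
Each tape is two-way infinite and has one head.

A \df{history} is a sequence of configurations, each obtained from the previous one
by changing the state, rewriting the scanned cells and moving each head by at most
one cell.
Step $t$ is a \df{fault} if it does not follow the transition function.
The $t$-th \df{output} is the value of $\out$ on the state at time $t$.
\end{definition}

\begin{definition}[Noise]
A history is \df{$(\eps,B)$-noisy} if, for every $t\ge1$, every interval
$I\subseteq[0,t)$ of steps contains at most $\eps|I|+B(t)$ faults.
\end{definition}

This is the rate-and-burst constraint used for network traffic~\cite{Cruz,BKRSW},
with a burst allowance that may grow.
Our statements hold for \emph{all} noisy histories, so no limit is put on what the
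adversary knows.
The adversary can falsify any particular output, and so the answer has to be read
from the majority of the outputs.

\subsection{Codes}

Fix a universal one-tape machine with polynomial slowdown.
Let $M_2$ be a machine with program $P$ and let $x$ be its input.
If it halts, its result $M_2(x)$ is $0$ or $1$; otherwise put $M_2(x)=*$.
Given $0<\delta\le1$, let
\[
  c=\lceil 4/\delta\rceil,\qquad \omega={\vdash}\,1^c\,;P\,;x,\qquad m=|\omega|.
\]

\begin{definition}[Code]\label{def:code}
For a positive integer $\La$, the configuration $\varphi_\La(\omega)$ has three
nonblank tapes.
On the first, each letter of $\omega$ is written $300\La$ times and followed by
$300\La$ copies of a separator $\#$.
The second holds $6\La$ copies of a symbol $\bullet$.
The third holds $\La$ copies of each of three symbols $00$, $10$, $11$, in this order.
The first two heads are at the right ends of these strings, and the third is at the
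left end of its string.
\end{definition}

\subsection{The result}

\begin{theorem}[Main]\label{thm:main}
There are a multitape Turing machine $M_1$ and constants $\eps>0$ and $C$ with the
following property.
Let $0<\delta\le1$ and $\beta\ge1$, let $M_2,x,\omega,m$ be as above, and put
\[
  B(t)=\beta t^{1-\delta},\qquad \La_0=\lceil (C\beta m^4)^{1/\delta}\rceil .
\]
In every $(\eps,B)$-noisy history of $M_1$ that starts from $\varphi_{\La_0}(\omega)$:
\begin{enumerate}[\upshape(a)]
\item For every $t\ge C\La_0$, all but $t/100$ of the first $t$ outputs belong to
  $\{*,M_2(x)\}$.
\item If $M_2$ halts on $x$ within $T$ steps, then for every
  $t\ge(\beta(m+T))^{C/\delta}$, all but $t/100$ of the first $t$ outputs equal $M_2(x)$.
\end{enumerate}
\end{theorem}

Neither $M_1$ nor $\eps$ depends on $\beta$ or $\delta$, and the code does not depend
on $T$.
At the price of exponential slowdown, $t^{1-\delta}$ can be raised to $t/\log^5t$
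(Remark~\ref{rem:log}).
The case $\delta=1$ already covers bursts of any fixed length $\beta$ separated by
gaps of length $O(\beta)$.
Random noise is another special case.

\begin{corollary}\label{cor:random}
Let the set of faults be random, and suppose that it contains each finite set $A$
with probability at most $(\eps/6)^{|A|}$.
Take $\delta=1/2$.
Then with probability $1-O(2^{-\beta})$, conclusions {\upshape(a)} and {\upshape(b)} hold
for all the stated times at once, whatever the faulty steps do.
\end{corollary}

For random noise, the machine of~\cite{CG21} is faster than ours and has only one
tape.
For our noise model, one tape is not enough.

\begin{proposition}\label{prop:one}
Theorem~\ref{thm:main} fails for every one-tape machine $M_1$, even for $\delta=1$,
with any finite encoding of the input and any time bounds.
\end{proposition}

Section~\ref{sec:structure} describes the tapes of $M_1$, and
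Section~\ref{sec:simulation} gives its rules.
Section~\ref{sec:faults} analyzes each component in the presence of faults.
The results above are proved in Section~\ref{sec:proof}.

\section{Program Structure}\label{sec:structure}

\subsection{Removing the state}

Since the state is of little use, we first dispose of it.

\begin{definition}[Stateless machine]
A \df{stateless machine of radius $R$} has a fixed number of tapes, one head on each,
and no state.
In a \df{proper} step it reads the scanned symbols.
As a function of these, it emits an output, rewrites cells within distance $R$ of
the heads, and moves each head by at most $R$ cells.
A \df{fault} does the same things in an arbitrary way.
\end{definition}

\begin{lemma}\label{lem:stateless}
For every stateless machine there are a Turing machine and a constant $c_0$ such that
the following holds.
Every $(\eps,B)$-noisy history of the Turing machine can be cut into pieces of at
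most $c_0$ steps, which form a history of the stateless machine.
This history is $(O(\eps),B')$-noisy, where $B'(t)=O(B(2c_0t))$.
During a piece that follows a proper step, the Turing machine repeats the output of
that step.
\end{lemma}

\begin{proof}
The Turing machine performs a proper step by a routine of exactly $c_0$ steps.
Its state contains a counter modulo $c_0$, which is initially $0$ and is increased
at every fault-free step.
When the counter is $0$, the routine starts afresh.
It ignores the rest of the state, except that it keeps the stored output until its
last step.

Cut a history from left to right.
If the counter is $0$ and the next $c_0$ steps are fault-free, they form a piece,
which is a proper step.
Otherwise the next single step forms a piece, which we count as a fault.
If there is no fault within distance $c_0$ of step $t$, then the counter is $0$ at
some time in $(t-c_0,t]$.
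That time is not interior to a piece, so it starts a proper piece containing step $t$.
Hence each original fault accounts for at most $2c_0+1$ faulty pieces.
An interval of $s$ among the first $t$ pieces, widened by $c_0$ steps at both ends,
has at most $3c_0s$ steps and ends by time $2c_0t$.
The noise bound follows.
\end{proof}

Until the end of Section~\ref{subsec:epochs}, $M_1$ is a stateless machine.

\subsection{Stacks and counters}

All tapes except the ruler are used as \df{stacks}.
The stack consists of the scanned cell, called its \df{top}, and all the cells to the
left, which we say are \df{below} it.
To \df{pop} is to move the head left.
To \df{push} a symbol is to move the head right and write that symbol.
Popping is always possible, since a stack has no bottom.

A \df{counter} is a stack on which proper steps push only the \df{token} $\bullet$.
Any other symbol in it is a \df{gap}.
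The counter is \df{on} if its top is a token, and \df{off} otherwise.
Its \df{height} is the number of cells from the lowest token to the top inclusive,
or $0$ if it has no token.
A \df{hole} is a gap above the lowest token.
A counter that is on has positive height, but a counter of positive height may be
off, because of a hole.

We will often use the following facts.
Every step changes the height of a counter by $O(1)$.
A proper step adds no gap and no hole to a counter.
A fault adds $O(1)$ of each, all within distance $R$ of the head.

\subsection{List of tapes}

\begin{enumerate}[1.]
\item The \df{ring} consists of counters $X_0,\dots,X_{11}$, with indices modulo $12$.
\item The \df{ruler} has two binary tracks, numbered $1$ and $2$.
  A symbol that is not a pair of bits is read as $00$.
\item The four \df{filters} $Z_1^+,Z_2^+,Z_1^-,Z_2^-$ are counters used to repair the
  ruler.
\item The \df{registers} are a constant number of counters, each of which \df{shows} the
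  bit $1$ when it is on and $0$ when it is off.
  They form three groups, $\State$, $\Next$ and $\Symb$.
\item Two \df{data stacks} hold the simulated tape.
\end{enumerate}
The three nonblank tapes of Definition~\ref{def:code} are the first data stack, the
counter $X_0$ and the ruler.

\section{The Simulation}\label{sec:simulation}

\subsection{The shuttle}\label{subsec:shuttle}

The machine $M_1$ imitates a simple fault-free device, which we call the \df{shuttle}.
It has a finite control and two stacks of letters, the first of which initially
holds $\omega$.
Each state $q$ names one stack as the \df{source} and the other as the \df{target}.
It also carries an output $\out(q)$ and a bit called the \df{flag}.
In one \df{move}, the shuttle pops a letter $a$ from the source, pushes a letter
$G(q,a)$ on the target, and enters the state $F(q,a)$.

The moves are grouped into \df{passes}.
A pass that starts with $n$ letters on the source has $n+1$ moves.
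The last move finds the source empty, and is made from a state in which $F$ and $G$
ignore $a$.
Only this move exchanges source and target, and only this move may enter a state
whose flag is $1$.
The shuttle recognizes the last letter of the source by a tag, which it attaches to
the first letter it writes in each pass.
In the first pass, the letter $\vdash$ serves as the tag.

In effect, the shuttle goes back and forth over a tape that grows by one cell at
each turn.
It can therefore run two one-tape machines on separate tracks, making one step of
each in every two passes.

The first of these is the universal machine, applied to $P$ and $x$.
The shuttle's output is $*$ until this machine halts, and $M_2(x)$ afterwards.

The second is a timer, which works in rounds $i=1,2,\dots$.
In round $i$ it gives $c$ signals while walking over the block $1^c$, and then counts
in binary from $0$ to $2^i$.
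Round $i$ takes at least $2^i$ and at most $O(c+2^i)$ steps.
The shuttle raises its flag at the end of each pass in which a signal is given.
Consequently:
\begin{align}
 &\text{the flag is raised for the $(j+1)$-st time within $O(c\,2^{j/c})$ passes;}
   \label{eq:often}\\
 &\text{it is raised at most $c(1+\log_2s)$ times in the first $s$ passes.}
   \label{eq:rare}
\end{align}
The shuttle is one fixed device, independent of $\omega$.

\subsection{The ring}

Suppose that the set of ring counters that are on is $\{X_i\}$ or $\{X_i,X_{i+1}\}$.
Then a proper step is called an \df{$i$-step}.
It pushes $g$ tokens on $X_{i+1}$ and pops each of the other eleven ring counters
twice.
The number $g\in\{1,2,3,6\}$ is the \df{gain}.
It is specified below, along with the action of the $i$-step on the other tapes.

In all remaining cases a proper step pops all twelve ring counters twice, outputs
$*$, and does nothing else.

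Without faults, $i$-steps are repeated until $X_i$ is empty, and then $(i+1)$-steps
begin.
Such a stretch is \df{phase $i$}; with faults, phases are defined in
Section~\ref{subsec:ring}.
A \df{work period} consists of phases $0,\dots,11$ and imitates one move of the shuttle.

\subsection{The ruler}

Ideally the ruler holds $00$ on $[0,\La)$, then $10$ on $[\La,2\La)$, and $11$ on
$[2\La,3\La)$.
Thus track $\nu$ changes from $0$ to $1$ at $\nu\La$.
We call $\La$ the \df{scale}.
The head sweeps this interval rightward in even phases and leftward in odd ones.

\paragraph{Sweeping rule.}
For even $i$, an $i$-step does the following for $\nu=1,2$.
\begin{enumerate}[1.]
\item Let $z_\nu=1$ if $Z_\nu^+$ is on, and $z_\nu=0$ otherwise.
\item Pop $Z_\nu^+$ once.
  Then, if the scanned bit of track $\nu$ is $1$, push two tokens on it.
\item Replace the scanned bit of track $\nu$ by $z_\nu$.
\item Pop $Z_\nu^-$ six times.
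\end{enumerate}
The ruler head then moves one cell to the right.
The gain is $1$ if $z_1z_2=00$, is $3$ if $z_1z_2=10$, and is $2$ otherwise.

For odd $i$ the rule is the \df{mirror image} of this one.
That is, we exchange left with right, the bit $0$ with the bit $1$, track $1$ with
track $2$ (along with their filters), and the superscript $+$ with $-$.

A rightward sweep erases stray zeros to the right of a boundary, at the cost of
enlarging stray groups of ones to its left.
The next sweep erases those.
The gains are chosen to pull the turning points toward $0$ and $3\La$.

\paragraph{Dilation rule.}
One register of the group $\State$, called $\Flag$, holds the shuttle's flag.
If $\Flag$ is on and $i\in\{8,9,10,11\}$, an $i$-step uses the following table instead
of the sweeping rule.
It also pops each filter six times.
\begin{center}
\begin{tabular}{c|cccc}
$i$ & 8 & 9 & 10 & 11\\ \hline
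write on the ruler & $00$ & $10$ & $11$ & nothing\\
move by one cell & right & right & right & left\\
gain & 2 & 2 & 6 & 2
\end{tabular}
\end{center}
This paints a new ruler, about three times as long as the old one.

\subsection{The work period}

Encode the states and letters of the shuttle as bit strings, with the starting state
encoded by zeros.
Extend $F$, $G$ and the attributes of states arbitrarily to all strings of these
lengths.
The groups $\State$ and $\Next$ each hold a state, and $\Symb$ holds a letter.

Every $i$-step pops every register once.
If it \df{loads} the register with the bit $1$, it then pushes $400$ tokens; loading
with $0$ pushes nothing.
If it \df{clears} the register, it pops $30000$ times instead of once.

The remaining actions of an $i$-step are listed below.
The names of the groups stand for the values they currently show, and $\State$
determines which data stack is the source.
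A symbol that is not a letter is loaded as a string of zeros.
\begin{center}
\begin{tabular}{c|p{6.3cm}|p{5.1cm}}
$i$ & data stacks & registers\\ \hline
0 & pop $4000$ cells of the source if its top is $\#$, and one cell otherwise & \\
1 & pop one cell of the source & load $\Symb$ with the top of the source\\
2 & pop one cell of the source if its top is $\#$, and $4000$ cells otherwise & \\
3 & push $100$ copies of $G(\State,\Symb)$ on the target
  & load $\Next$ with $F(\State,\Symb)$\\
4 & push $100$ copies of $\#$ on the target & \\
5 & & clear $\State$ and $\Symb$\\
6 & & load $\State$ with $\Next$\\
8 & & clear $\Next$
\end{tabular}
\end{center}
The output is $\out(\Next)$ for $i=5,6,7$, and $\out(\State)$ otherwise.
No register is consulted in the phase right after its loading.
That phase lets a few wrongly pushed tokens drain away, and so plays the role of a
majority vote.

This completes the definition of $M_1$.
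Its radius is $R=30000$.

\section{Faults}\label{sec:faults}

Write $\eps=\eta^{12}$.
Constants in $O(\cdot)$ depend only on the machine just defined, and $\eta$ is
sufficiently small in terms of them.
When a hypothesis contains an $O(\cdot)$, its constant will be supplied by
Lemma~\ref{lem:ring} or Lemma~\ref{lem:register}.
The constants of those two lemmas do not depend on the other components.

\subsection{Sparse sets}

Fix an integer $w\ge1/\eps$.

\begin{definition}[Sparsity]
A set of steps or of cells is \df{$\alpha$-sparse} if every interval of $s$ integers
contains at most $\alpha(s+w)$ of its elements.
\end{definition}

\emph{Throughout Section~\ref{sec:faults} we assume that the faults form an
$\eps$-sparse set.}
In the next two lemmas, $\alpha\ge\eps$ is below a sufficiently small constant.
In particular $\alpha w\ge1$, so additive constants are absorbed in $O(\alpha w)$.

\begin{lemma}[Draining]\label{lem:drain}
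Let $U(t)$, $t\ge t_0$, be nonnegative integers, let $k\ge1$ be a constant, and let
$E$ be an $\alpha$-sparse set of steps.
Suppose that a step in $E$ increases $U$ by at most $O(1)$, and that every other step
takes $U$ to at most $\max(U-k,0)$.
Then:
\begin{enumerate}[\upshape(a)]
\item $U(t)\le\max(U(t_0)-k(t-t_0)/2,\,0)+O(\alpha w)$.
\item The times with $U>0$ form an $O(\alpha+U(t_0)/w)$-sparse set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t'\in[t_0,t]$ be minimal such that $U\ge k$ throughout $[t',t)$.
Then
\[
 U(t)\le U(t')-k(t-t')+O(\alpha)(t-t'+w)\le U(t')-k(t-t')/2+O(\alpha w).
\]
Either $t'=t_0$ or $U(t')=O(1)$, which gives (a).
In any interval, the number of steps outside $E$ made with $U>0$ is at most the
starting value of $U$ plus the total increase of $U$.
The starting value is at most $U(t_0)+O(\alpha w)$ by (a), and (b) follows.
\end{proof}

\begin{lemma}[Steady motion]\label{lem:steady}
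Suppose that a head moves right at every step outside an $\alpha$-sparse set $E$.
\begin{enumerate}[\upshape(a)]
\item A time interval over which it advances by at most $s$ cells has length $O(s+w)$.
\item The cells within distance $R$ of the head at the steps of an $\alpha'$-sparse set
  form an $O(\alpha')$-sparse set.
\item The steps at which the head scans a cell of an $\alpha'$-sparse set form an
  $O(\alpha+\alpha')$-sparse set.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\ell$ steps the head advances by at least $\ell-(R+1)\alpha(\ell+w)$, which gives (a).
So all the times at which the head is within distance $R$ of a given interval of $s$
cells lie in a time interval of length $O(s+w)$.
This gives (b).
For (c), note that in $s$ steps the head ranges over $O(s)$ cells.
Between two steps outside $E$ made at the same cell, some step in $E$ must carry the
head back onto or across that cell.
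Each step in $E$ does this for at most $R$ cells.
\end{proof}

\subsection{The ring}\label{subsec:ring}

Put $\kappa=\eta^3$, so that $\eps=\kappa^4$.

\begin{definition}[Phases]
Phase $0$ of the first work period begins at time $0$.
Suppose that phase $i$ begins at time $t_0$.
The cells then in the stack $X_i$ are \df{old}.
A cell ceases to be old when it is popped, or when a fault occurs with the head within
distance $R$ of it.
The other cells of the stack are \df{new}; they lie above all the old ones.
The phase ends, and phase $i+1$ begins, at the first time $t_1$ at which no old token
is left.
A step in $[t_0,t_1)$ is \df{good} if it is a proper $i$-step, and \df{bad} otherwise.
\end{definition}

\begin{definition}[Readiness]
The ring is \df{ready} for phase $i$ if the holes of $X_i$ form a $\kappa^2$-sparse set,
and each other ring counter has height at most $\kappa w$ and at most $\kappa^3w$ holes.
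\end{definition}

\begin{lemma}[Ring]\label{lem:ring}
Suppose that at time $t_0$ the ring is ready for phase $i$, and that $X_i$ has height
$H\ge4w$.
Then, whatever the tapes outside the ring contain:
\begin{enumerate}[\upshape(a)]
\item The bad steps of the phase form an $O(\kappa)$-sparse set.
\item The phase has length $(1\pm O(\kappa))H/2$.
\item At its end the ring is ready for phase $i+1$, and the height of $X_{i+1}$ is
  within $O(\kappa)H$ of the sum of the gains of the good steps.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the ten ring counters other than $X_i$ and $X_{i+1}$ \df{idle}, and let
\begin{align*}
 U={}&7\cdot(\text{total height of the idle counters})
     +(\text{number of new cells of }X_i)\\
   &+50\cdot(\text{number of new gaps of }X_i).
\end{align*}
Initially $U\le70\kappa w$, and every step increases $U$ by at most $O(1)$.

Let $E$ consist of the faults, and of the proper steps that pop $X_i$ while its top is
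an old gap.
Such a gap was a hole at time $t_0$, because an old token is still below it.
The cells that cease to be old during $s$ steps form an interval of length $O(s)$.
Hence $E$ is $O(\kappa^2)$-sparse.

A step outside $E$ is of one of three kinds.
\begin{enumerate}[1.]
\item It is an $(i-1)$-step.
  Then the idle counter $X_{i-1}$ is on and is popped, no idle counter grows, and $X_i$
  receives at most $6$ tokens.
  So $U$ decreases.
\item It is not an $(i-1)$-step, and $X_i$ is off.
  Then it pops $X_i$, whose top must be a new gap.
  The idle counters gain at most $6$ in total height.
  Since $50>7\cdot6$, again $U$ decreases.
\item It is not an $(i-1)$-step, and $X_i$ is on.
  Then it is not a $j$-step for any $j\ne i$, so it pops $X_i$ and all the idle counters.
  So $U$ decreases if it is positive, and stays $0$ otherwise.
\end{enumerate}
If $U=0$, only the third kind is possible.
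The idle counters are then off, so the step is good.
Now Lemma~\ref{lem:drain}(b) gives (a).

Good steps move the head of $X_i$ two cells left.
That head stays within $O(1)$ of, or above, the lowest old token during the phase, and
is within $O(1)$ of it at the end.
So the phase has a finite length $N$, and $2N=H\pm O(\kappa)(N+w)$.
This gives (b), and also $N\ge w$.

For (c), Lemma~\ref{lem:drain}(a) gives $U(t_1)=O(\kappa^2w)$.
All the tokens of $X_i$ are now new.
So $X_i$ and the idle counters have height at most $\kappa w$.
By Lemma~\ref{lem:drain}(b), $U$ was $0$ at some time during the last $w$ steps.
All holes of these eleven counters are due to faults since that time, and so they
number $O(\eps w)\le\kappa^3w$.

The head of $X_{i+1}$ moves right at every good step.
By Lemma~\ref{lem:steady}(b), the holes that faults make in this counter form an
$O(\eps)$-sparse set.
Together with the at most $\kappa^3w$ initial holes, they form a $\kappa^2$-sparse set.
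Finally, its height starts at no more than $\kappa w$, grows by the gain at each good
step, and changes by $O(1)$ at each bad step.
\end{proof}

Since every phase has length at least $w$, the bad steps of any succession of such
phases also form an $O(\eta^3)$-sparse set.
Note that the length of a phase is determined, up to a small relative error, at its
beginning.

\subsection{The ruler}

\begin{definition}[Tuning]
Consider the beginning of an even phase $i$.
Let $H$ be the height of $X_i$ and let $y_0$ be the position of the ruler head, relative
to some chosen origin.
The ruler is \df{tuned} with scale $\La$ and \df{blur} $d$ if the following hold.
\begin{enumerate}[(T1)]
\item $|y_0|\le0.03\La$ and $|y_0+H/2-3\La|\le0.02\La$.
\item The filters $Z_\nu^+$ have height at most $\eta^2\La$, and the filters $Z_\nu^-$
  have height at most $7\La$.
\item For $\nu=1,2$ there are cells $u_\nu,v_\nu$ within distance $d$ of $\nu\La$ such
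  that, for all $s\ge0$, track $\nu$ has
  \begin{align*}
   &\text{at most $\eta^2(s+w)$ ones in } [u_\nu-s,u_\nu]\cap[y_0,\infty),\\
   &\text{at most $\eta(s+w)$ zeros in } [v_\nu,v_\nu+s]\cap(-\infty,2.97\La].
  \end{align*}
\end{enumerate}
For an odd phase, take the mirror image of these conditions under $y\mapsto3\La-y$.
\end{definition}

Nothing is assumed about track $\nu$ between $u_\nu$ and $v_\nu$.
The point of the next lemma is that this zone grows by only $w$ in a sweep, although
the sweep may contain on the order of $\eps\La$ faults.

\begin{lemma}[Sweep]\label{lem:sweep}
Suppose that at the beginning of a phase the ring is ready, and the ruler is tuned
with scale $\La\ge w/\eta$ and blur $d\le\sqrt\eta\,\La$.
Then the phase has length between $2.9\La$ and $3.1\La$.
Suppose also that all its steps outside an $O(\eta^3)$-sparse set $E$ are good and use
the sweeping rule.
Then at its end the ruler is tuned with scale $\La$ and blur $d+w$.
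\end{lemma}

\begin{proof}
By symmetry we may assume that the phase is even.
Its length is given by (T1) and Lemma~\ref{lem:ring}.
The final position of the head is $y_1=y_0+H/2\pm O(\eta^3)\La$, so
$|y_1-3\La|\le0.03\La$.

Call a ruler cell \df{spoiled} if it is within distance $R$ of the head at some step
of $E$.
Call a step \df{plain} if it is made at an unspoiled cell; such a step is not in $E$.
Let $\tau(y)$ be the first time in the phase at which the head is at or to the right
of $y$.
An unspoiled cell $y\in[y_0,y_1)$ is visited exactly once, at time $\tau(y)$, and
still has its original content then.
These visits are all the plain steps.
By Lemma~\ref{lem:steady}, for $y_0\le y\le y'\le y_1$,
\begin{equation}\label{eq:plain}
 \begin{gathered}
 \text{the spoiled cells in $[y,y')$ and the non-plain steps in $[\tau(y),\tau(y'))$}\\
 \text{number } O(\eta^3)(y'-y+w).
 \end{gathered}
\end{equation}
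Fix a track $\nu$, and write $u=u_\nu$, $v=v_\nu$ and $Z=Z_\nu^+$.

\emph{1. Left of the boundary, errors grow by at most a constant factor.}
Let $h(y)$ be the height of $Z$ at time $\tau(y)$, and fix $s$ with $0\le s\le u-y_0$.
Let $y$ be the last cell of $[y_0,u-s]$ with $h(y)=0$, or let $y=y_0$ if there is none.
Put $\sigma=u-y$.
By (T2) and $u-y_0\ge\La/2$, we have $h(y)\le2\eta^2\sigma$ in both cases.

Between times $\tau(y)$ and $\tau(u+1)$, the height increases only at non-plain steps
and at plain steps that read a $1$.
By (T3) and \eqref{eq:plain}, there are $O(\eta^2)(\sigma+w)$ of these.
Every other step lowers the height if it is positive.
So only $O(\eta^2)(\sigma+w)$ unspoiled cells of $[y,u]$ have $h>0$.
They include all the unspoiled cells of $(y,u-s]$.
Therefore $\sigma-s=O(\eta^2)(\sigma+w)$, and $\sigma=O(s+w)$.

A plain step writes a $1$ only if $h>0$.
Thus after the sweep the number of ones in $[u-s,u]$ is
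\begin{equation}\label{eq:left}
  O(\eta^2)(s+w)\le\eta(s+w).
\end{equation}

\emph{2. Right of the boundary, old errors are erased.}
Measure the position of the head of $Z$ from where it is at time $\tau(v)$.
A plain step moves it by $+1$ on reading a $1$, and by $-1$ on reading a $0$.
Let $v+s\le y_1$.
By (T3) and \eqref{eq:plain}, its position at time $\tau(v+s)$ is at least
\[
   s-O(\eta)(s+w)-2r,
\]
where $r$ is the number of cells of $[v,v+s)$ beyond $2.97\La$.
Here $r\le0.07\La$, and $r=0$ unless $s\ge0.9\La$.
So the position is positive whenever $s\ge w$.

It follows that at a plain step at or beyond $v+w$, the top cell of $Z$ entered the
stack after time $\tau(v)$.
If this step writes a $0$, that cell is a gap made by a fault after time $\tau(v)$,
and the step pops it.
Each fault makes $O(1)$ gaps.
Using \eqref{eq:plain} again, after the sweep the number of zeros in
$[v+w,v+w+s]\cap(-\infty,y_1]$ is
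\begin{equation}\label{eq:right}
  O(\eta^3)(s+w)\le\eta^2(s+w).
\end{equation}
Since $y_0\le0.03\La$, the bounds \eqref{eq:left} and \eqref{eq:right} are the mirror
image of (T3), with the cells $u$ and $v+w$.

\emph{3. The turning points.}
By \eqref{eq:left} and \eqref{eq:right}, all but
$O(\eta^2\La+d+w)=O(\sqrt\eta)\La$ of the plain steps write the ideal content of the
ruler.
The gain of a plain step is determined by what it writes.
By Lemma~\ref{lem:ring}(c), the next phase therefore begins with height
\[
 H'=(\La-y_0)+3\La+2(y_1-2\La)\pm O(\sqrt\eta)\La=2y_1-y_0\pm O(\sqrt\eta)\La .
\]
Hence $|y_1-H'/2|\le|y_0|/2+O(\sqrt\eta)\La\le0.02\La$.
Together with the bound on $y_1$, this is the mirror image of (T1).

\emph{4. The filters.}
A step outside $E$ raises $Z_\nu^+$ by at most $2$, so its final height is at most $7\La$.
Lemma~\ref{lem:drain}(a) with $k=6$ shows that the final height of $Z_\nu^-$ is
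$O(\eta^3w)\le\eta^2\La$.
This is the mirror image of (T2).
\end{proof}

\begin{lemma}[Dilation]\label{lem:dilation}
Suppose that at the beginning of phase $8$ the ring is ready, and the ruler is tuned
with scale $\La\ge w/\eta$.
Suppose that $\Flag$ is on at all but $O(\eta^3)\La$ steps of each of the phases
$8,\dots,11$.
Let $\La'\in[2.9\La,3.1\La]$ be the length of phase $8$.
Then phases $9$, $10$ and $11$ have lengths $\La'$, $\La'$ and $3\La'$, up to
$O(\eta^3)\La$.
After them the ring is ready, and the ruler is tuned with scale $\La'$ and blur at
most $\sqrt\eta\,\La'/2$.
The estimate of each length uses the hypothesis on $\Flag$ only for the earlier phases.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ring} four times, with gains $2,2,6,2$.
It gives the lengths, and shows that $X_0$ ends with height $6\La'\pm O(\eta^3)\La$.
All but $O(\eta^3)\La$ steps are good and use the dilation rule.
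Take as the new origin the position of the ruler head at the beginning of phase $8$.
The final position of this head is $y_0=\pm O(\eta^3)\La$, so (T1) holds.
Lemma~\ref{lem:drain}(a), with $\La$ in place of $w$, gives (T2).

A cell that is never within distance $R$ of the head at an exceptional step is written
at most once, and is written if it lies between the head's extreme positions.
So all but $O(\eta^3)\La$ cells of $[y_0,3\La']$ hold their ideal content for scale $\La'$.

For $y\le\nu\La'$, let $e(y)$ count the ones of track $\nu$ in
$(y,\nu\La']\cap[y_0,\infty)$.
Choose $u_\nu$ to maximize $e(y)-\eta^2(\nu\La'-y)$, as in the rising sun lemma.
By maximality there are at most $\eta^2(s+1)$ ones in $[u_\nu-s,u_\nu]\cap[y_0,\infty)$.
The maximum is nonnegative and $e=O(\eta^3)\La$, so $\nu\La'-u_\nu=O(\eta)\La$.
Choose $v_\nu$ in the same way, using the zeros between $\nu\La'$ and $2.97\La'$.
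Then (T3) holds with blur $O(\eta)\La$.
\end{proof}

\subsection{Registers}

In the next lemma, the bit \df{offered} to a register at a step is the bit with which
a good step would load it.

\begin{lemma}[Register]\label{lem:register}
Let $L\ge w$.
Suppose that a register has height at most $\eta L$ at the beginning of its load phase.
Suppose that Lemma~\ref{lem:ring} applies to all the phases considered, and that those
up to its clear phase have lengths between $L$ and $30L$.
\begin{enumerate}[\upshape(a)]
\item From the end of the clear phase until the next load phase, its height is
  $O(\eta^3w)$.
\item Suppose that the bit $b$ is offered at all but $\eta L$ steps of the load phase.
  Then from the end of the following phase until the clear phase, the register shows
  $b$ at all but $O(\eta^3)L$ steps.
  If $b=0$, the exceptional steps form an $O(\eta^3)$-sparse set.
\end{enumerate}
The conclusions about any phase use the hypotheses only up to the end of that phase.
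\end{lemma}

\begin{proof}
Each phase up to the clear phase has $O(\eta^3)L$ bad steps.
So the height never exceeds $13000L$.
Now (a) follows from Lemma~\ref{lem:drain}(a), first with $k=30000$ and then with $k=1$.

If $b=0$, the height after the load phase is $O(\eta)L\le L/2$.
By Lemma~\ref{lem:drain}(a), it is $O(\eta^3w)$ one phase later.
Then Lemma~\ref{lem:drain}(b) applies.

If $b=1$, the head moves right by at least $399L-O(\eta)L$ in the load phase.
At most ten phases lie between the load phase and the clear phase, and in them it
moves left by at most $300L+O(\eta^3)L$.
So throughout these phases the top cell is one that entered the stack after the load
phase began.
If it is a gap, it was made by a fault since then, and a good step pops it.
There are $O(\eta^3)L$ such gaps.
\end{proof}

The constant in conclusion (b) does not depend on the number of wrong offers.
This is why errors do not accumulate from one work period to the next.

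\subsection{Colonies}

Match the work periods with the moves of the shuttle, in order, and group them into
passes accordingly.
Suppose that a work period corresponds to a move from state $q$ to state $q'$.
The \df{correct values} in this period are as follows.
\begin{itemize}
\item For $\State$: the state $q$ in phases $0,\dots,4$, and $q'$ in phases $8,\dots,11$.
\item For $\Next$: the state $q'$ in phases $5,6,7$.
\item For $\Symb$: the letter read, in phase $3$.
  Nothing is required in the last move of a pass.
\end{itemize}
A step is \df{regular} if it is good, and every register that has a correct value at
that time shows it.

\begin{lemma}[Colonies]\label{lem:colonies}
Suppose that in two consecutive passes every phase has length between $L$ and $30L$,
and has $O(\eta^3)L$ irregular steps.
If the shuttle reads the letter $a$ in a work period of the second pass, then the top
of the source is $a$ at all but $O(\eta^3)L$ steps of phase $1$ of that period.
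The hypothesis is needed only up to the end of that phase.
The same holds for the very first pass, with $L=\La_0$.
\end{lemma}

\begin{proof}
In the writing pass, regular steps push $100$ copies of the correct letter in phase $3$
and $100$ copies of $\#$ in phase $4$.
They leave the target alone in the other phases.
Cut the target at the positions of its head at the beginning and end of each work
period, and at the end of each phase $3$.
This divides it into \df{runs}, each of length between $99L$ and $3001L$.
Each work period makes a \df{colony}: a run of a letter, covered by a run of $\#$.

Call a cell \df{stained} if it has been within distance $R$ of the head at an irregular
step of these passes.
An unstained cell holds the symbol of its run.
The head is near a given run during only $O(1)$ work periods of the writing pass.
So each run ends that pass with $O(\eta^3)L$ stained cells.
The initial configuration consists of such colonies too, without stains.

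In the reading pass, regular steps only pop this stack.
We show by induction that, when the period that reads a colony begins, the head is in
the colony's run of $\#$ or at most $O(\eta^3)L$ cells above it.
This is true for the topmost colony.
Count any cells above the run as holding wrong symbols.

In phase $0$, a regular step that sees $\#$ pops $4000$ cells.
Only $O(\eta^3)L$ steps see a wrong symbol, because a regular step removes the symbol
it sees, and an irregular step makes only $O(1)$ wrong symbols.
Since the phase has at least $L$ steps and $4000L>3001L$, the head reaches the run of
$a$ during the phase.
From then on it descends by one cell per step, with $O(\eta^3)L$ exceptions.
So it ends at most $31L$ cells below the top of this run.
It can be back above the run only because of irregular steps, hence by at most
$O(\eta^3)L$ cells.

In phase $1$ the head descends by at most $31L$ more cells, so it does not pass the
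bottom of the run.
As before, it sees $a$ at all but $O(\eta^3)L$ steps.

If another colony lies below, phase $2$ repeats the argument for phase $0$, with $\#$
and the other symbols exchanged.
It leaves the head at most $31L$ cells below the top of the next run of $\#$, and at
most $O(\eta^3)L$ cells above that run.
Phases $3,\dots,11$ move the head by $O(\eta^3)L$ in all.
This completes the induction.
The constants do not grow from colony to colony: the head is near each run in only
$O(1)$ periods, and any cells above a run that has been reached were added by
irregular steps of these periods.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Epochs}\label{subsec:epochs}

The flag divides the work periods into \df{epochs} $j=0,1,\dots$.
Epoch $j$ ends with the period in which the shuttle raises its flag for the
$(j+1)$-st time.
The first $s$ passes contain at most $(m+s+1)^2$ moves.
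By \eqref{eq:often} and $c\le m$, there is a constant $C_1$ such that epochs
$0,\dots,j$ together contain at most
\[
   n_j=C_1m^2\,4^{j/c}
\]
work periods.

\begin{lemma}[Simulation]\label{lem:simulation}
Let $B(t)=\beta t^{1-\delta}$ and $\La_0^\delta\ge240C_1^2\beta m^4/(\eps\eta)$.
For every $(\eps,B)$-noisy history of the stateless machine $M_1$ that starts from
$\varphi_{\La_0}(\omega)$, there are scales $\La_j$ with
$2.9\La_j\le\La_{j+1}\le3.1\La_j$ such that the following holds.
Every phase of epoch $j$ has length between $2.8\La_j$ and $10\La_j$, and has
$O(\eta^3)\La_j$ irregular steps.
\end{lemma}

\begin{proof}
We use induction on the phases.
When epoch $j$ begins, its scale $\La_j\ge2^j\La_0$ is known.
Put
\[
  t_j=120\,n_j\La_j,\qquad w_j=\lceil B(t_j)/\eps\rceil .
\]
The faults in $[0,t_j)$ are $\eps$-sparse for $w=w_j$.
In analyzing epoch $j$ we may pretend that there are no later faults.
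Indeed, the asserted lengths show that the epoch then ends by time $t_j$, so the
pretence does not affect it.
Since $w_j$ is nondecreasing, the bounds established in earlier epochs remain valid.

The choice of $c$ gives $16^{j/c}\le2^{\delta j}\le(\La_j/\La_0)^\delta$.
Therefore
\begin{equation}\label{eq:budget}
  n_jw_j\le\frac{240\beta}{\eps}\,n_j^2\La_j^{1-\delta}
   \le\frac{240\,C_1^2\beta m^4}{\eps\La_0^\delta}\,\La_j\le\eta\La_j .
\end{equation}

Along with the assertions of the lemma, we maintain the following at the beginning of
each phase of epoch $j$.
\begin{enumerate}[(i)]
\item The ring is ready.
\item The ruler is tuned with scale $\La_j$ and blur at most
  $\sqrt\eta\,\La_j/2+kw_j$, where $k$ is the number of completed phases of the epoch.
  This is not required at the last three phases of the epoch.
\item In each earlier load phase, the correct bit was offered at all but $\eta L$ steps,
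  where $L$ is the scale of that phase's epoch.
  This is not required for $\Symb$ in the last move of a pass.
\end{enumerate}
These hold at time $0$.
By \eqref{eq:budget}, the blur in (ii) is at most $\sqrt\eta\,\La_j$.

Consider the next phase.
Its length is as asserted, by the first part of Lemma~\ref{lem:sweep}, or by
Lemma~\ref{lem:dilation} if it is one of the last three of the epoch.
An epoch ends only at the end of a pass.
So if $L$ is the scale at some pass, all phases so far of that pass and the next have
lengths between $L$ and $10\cdot3.1L$; in fact they are at most
$3\cdot3.1^2L+O(\eta^3)L\le30L$.
Also $w_j\le\eta\La_j\le L$ in these passes.

Lemma~\ref{lem:register} therefore applies up to the end of the present phase.
Its hypothesis on the starting height holds at the first loading by
Lemma~\ref{lem:drain}, and later by its own part (a).
By (iii), each register shows its correct value at all but $O(\eta^3)\La_j$ steps.
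Before its first clearing, $\State$ shows the starting state by
Lemma~\ref{lem:drain}(b), since that state is encoded by zeros.
So the phase has $O(\eta^3)\La_j$ irregular steps.

In phases $3$ and $6$, every regular step offers the correct bits; in the last move of
a pass this is because $F$ ignores $\Symb$.
In phase $1$, Lemma~\ref{lem:colonies} shows that the correct bits are offered at all
but $O(\eta^3)\La_j$ steps.
This maintains (iii).

Lemma~\ref{lem:ring} maintains (i).
In phases $0,\dots,7$, every good step uses the sweeping rule.
In phases $8,\dots,11$, if the correct flag is $0$, the steps at which $\Flag$ is on
form an $O(\eta^3)$-sparse set, by Lemma~\ref{lem:register}(b).
In both cases Lemma~\ref{lem:sweep} maintains (ii).
If the correct flag is $1$, these four phases end the epoch.
Then Lemma~\ref{lem:dilation} defines $\La_{j+1}$ and establishes (ii) for the next epoch.
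\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First consider the stateless machine.
A regular step outputs $\out(q)$ or $\out(q')$, where the current work period
corresponds to the move from $q$ to $q'$.
By Lemma~\ref{lem:simulation}, an $O(\eta^3)$ fraction of the steps of each phase is
irregular.
The phase in progress at a time $t\ge\La_0$ has length $O(t)$, because consecutive
phases have comparable lengths.
So only $O(\eta^3)t$ of the first $t$ steps are irregular.
All the others are proper, and output $*$ or $M_2(x)$.

Suppose that $M_2$ halts within $T$ steps.
Then the shuttle outputs $M_2(x)$ from some pass $s=(m+T)^{O(1)}$ on.
By \eqref{eq:rare}, this pass belongs to an epoch $j\le c(1+\log_2s)$.
That epoch ends by time
\[
  t_j\le120\,C_1m^2\,4^{j/c}\,3.1^j\La_0=(\beta(m+T))^{O(1/\delta)} .
\]
Every regular step after this time outputs $M_2(x)$.

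Now pass to an ordinary Turing machine by Lemma~\ref{lem:stateless}.
This changes the noise rate, the parameter $\beta$, the times and the number of wrong
outputs by constant factors only.
Choose $\eta$ so small that the fraction $O(\eta^3)$ of wrong outputs is below $1/200$.
Then choose the noise rate of the theorem to be a sufficiently small constant multiple
of $\eta^{12}$, and choose $C$ sufficiently large.
This gives (a).
It also gives (b), because for the times $t$ considered there, the first $c_0(t_j+1)$
outputs are fewer than $t/200$.
\end{proof}

\begin{remark}[Longer bursts]\label{rem:log}
The form of $B$ was used only in \eqref{eq:budget} and in the monotonicity of $w_j$.
Suppose that the shuttle raises its flag after every pass, so that we can take
$n_j=(m+j+1)^2$.
Let $B(t)=\beta t/\log_2^5(t+1)$ and $\La_0=2^{\lceil C\beta m\rceil}$.
Then
\[
  n_jw_j\le\frac{240\beta\,(m+j+1)^4}{\eps\,(j+\log_2\La_0)^5}\,\La_j\le\eta\La_j
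\]
for large $C$.
So the theorem holds for this $B$ as well, with the time bound $2^{\beta(m+T)^{O(1)}}$
in (b).
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $I\subseteq[0,t)$ be an interval, and put $k=\lceil\eps|I|+\beta\sqrt t\,\rceil$.
The probability that $I$ contains $k$ faults is at most
\[
  \binom{|I|}{k}\Bigl(\frac\eps6\Bigr)^k\le\Bigl(\frac{e\eps|I|}{6k}\Bigr)^k
  \le2^{-\beta\sqrt t}.
\]
So the history fails to be $(\eps,\beta\sqrt t)$-noisy with probability at most
$\sum_{t\ge1}t^22^{-\beta\sqrt t}=O(2^{-\beta})$.
\end{proof}

\subsection{One tape}

The following argument uses crossing sequences, in the manner of Hennie~\cite{Hen}.

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Fix a one-tape machine and $\eps>0$.
We will find a constant $\beta$ and at most two infinite output sequences with the
following property.
From every configuration with finitely many nonblank cells, there is an
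$(\eps,\beta)$-noisy history whose outputs, from some time on, form one of these
sequences.
This proves the proposition.
Indeed, the theorem would provide three configurations that force $0$, $1$ and $*$,
respectively, to have lower frequency at least $0.99$.
Two of them would share an output sequence, which is impossible.

Put $K=\lceil3/\eps\rceil$.
First suppose that for some $\ell$, some fault-free run from some configuration stays
within $\ell$ cells for $K\ell$ steps.
In $3\ell$ faulty steps, through a fixed sequence of states, the adversary can install
the beginning of this run on $\ell$ cells around the head.
It then allows $K\ell$ proper steps, and repeats the procedure on the same cells.
The history is $(\eps,6\ell)$-noisy, and its outputs do not depend on the input.

Otherwise, every fault-free run of $s$ steps visits more than $s/K$ cells.
Put $D=\lceil(4K+1)/\eps\rceil$.
A \df{right script} is a finite history on a blank tape, with at most $4K+1$ faults,
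of the following form.
It begins at cell $1$ by setting the state, never moves left of cell $1$, and ends on
first reaching cell $D+1$.
Define left scripts symmetrically, and fix one script of each kind that exists.
Once the head is at the beginning of a blank half-line extending to the right, the
adversary can repeat the fixed right script forever.
This is $(\eps,8K+2)$-noisy, and produces a fixed sequence of outputs.

Now take any starting configuration and run it without faults for $s$ steps, where $s$
is large.
Let $\ell>s/K$ be the number of cells visited.
On one side of the input and the starting position, say the right, there are at least
$\ell/4$ boundaries between initially blank cells that have more than $D$ visited
cells beyond them.
One of these boundaries is crossed at most $4K$ times.
Keep only the part of the run to its right.
Replace each excursion to the left by one faulty step, which leaves the head in place
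and sets the state in which the head returns.
This gives a right script.
So a right script exists, and the adversary can start repeating the fixed one as soon
as the head first crosses this boundary.
\end{proof}

\section{Conclusions and future work}

A Turing machine with several tapes can compute, at polynomial cost, while an
adversary controls a constant fraction of its steps.
The construction has a single level: a self-repairing clock drives a repetition code,
and the clock is occasionally slowed down.
We have not tried to optimize $\eps$, the number of tapes, or the degree of the
polynomial.

Our theorem does not cover a burst allowance linear in $t$, that is, an adversary
restricted only to $\eps t$ faults among the first $t$ steps.
Such an adversary can erase a whole colony, so repetition codes will not do.
We do not know whether any machine resists it.
It is also open whether two tapes suffice, and whether the slowdown can be made
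proportional to the burst length.

Finally, all the control in our machine is done by counters, except for the ruler,
while the simulated tape is kept in two stacks.
Whether counters alone can compute reliably, a question raised in~\cite{CG12}, is not
settled here.

\begin{thebibliography}{99}

\bibitem{AAE}
D.~Angluin, J.~Aspnes and D.~Eisenstat,
\emph{Fast computation by population protocols with a leader},
Distributed Computing \textbf{21} (2008), 183--199.

\bibitem{ABGNV}
A.~Anshu, N.~P. Breuckmann, L.~Golowich, Q.~T. Nguyen and U.~Vazirani,
\emph{Classical adversarial fault-tolerance and PCPs},
arXiv:2608.16860, 2026.

\bibitem{BKRSW}
A.~Borodin, J.~Kleinberg, P.~Raghavan, M.~Sudan and D.~P. Williamson,
\emph{Adversarial queuing theory},
J. ACM \textbf{48} (2001), 13--38.

\bibitem{CG12}
I.~\c{C}apuni and P.~G\'acs,
\emph{A Turing machine resisting isolated bursts of faults},
arXiv:1203.1335, 2012.

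\bibitem{CG21}
I.~\c{C}apuni and P.~G\'acs,
\emph{A reliable Turing machine},
arXiv:2112.02152, 2021.

\bibitem{Cruz}
R.~L. Cruz,
\emph{A calculus for network delay, Part I},
IEEE Trans. Inform. Theory \textbf{37} (1991), 114--131.

\bibitem{Dij}
E.~W. Dijkstra,
\emph{Self-stabilizing systems in spite of distributed control},
Comm. ACM \textbf{17} (1974), 643--644.

\bibitem{DK}
B.~Dudek and A.~Kosowski,
\emph{Universal protocols for information dissemination using emergent signals},
Proc. 50th ACM Symposium on Theory of Computing, 2018.

\bibitem{G86}
P.~G\'acs,
\emph{Reliable computation with cellular automata},
J. Comput. System Sci. \textbf{32} (1986), 15--78.

\bibitem{G01}
P.~G\'acs,
\emph{Reliable cellular automata with self-organization},
J. Statist. Phys. \textbf{103} (2001), 45--267.

\bibitem{GKL}
P.~G\'acs, G.~L. Kurdyumov and L.~A. Levin,
\emph{One-dimensional homogeneous media, which erode finite islands},
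Problems Inform. Transmission \textbf{14} (1978), 223--226.

\bibitem{GR}
P.~G\'acs and J.~Reif,
\emph{A simple three-dimensional real-time reliable cellular array},
J. Comput. System Sci. \textbf{36} (1988), 125--147.

\bibitem{GS}
A.~G\'al and M.~Szegedy,
\emph{Fault tolerant circuits and probabilistically checkable proofs},
Proc. 10th Structure in Complexity Theory Conference, 1995.

\bibitem{Hen}
F.~C. Hennie,
\emph{One-tape, off-line Turing machine computations},
Information and Control \textbf{8} (1965), 553--578.

\bibitem{vN}
J.~von Neumann,
\emph{Probabilistic logics and the synthesis of reliable organisms from unreliable
components},
Automata Studies, Princeton University Press, 1956, 43--98.

\bibitem{Page}
E.~S. Page,
\emph{Continuous inspection schemes},
Biometrika \textbf{41} (1954), 100--115.

\bibitem{Sch}
L.~J. Schulman,
\emph{Coding for interactive communication},
IEEE Trans. Inform. Theory \textbf{42} (1996), 1745--1756.

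\bibitem{Sp}
D.~A. Spielman,
\emph{Highly fault-tolerant parallel computation},
Proc. 37th IEEE Symposium on Foundations of Computer Science, 1996.

\bibitem{Toom}
A.~L. Toom,
\emph{Stable and attractive trajectories in multicomponent systems},
Multicomponent Random Systems, Dekker, 1980, 549--575.

\end{thebibliography}

\end{document}
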